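\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Embedded disks of constant anisotropic mean curvature]
{Curvature and radius estimates for embedded disks of constant
anisotropic mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an embedded disk of nonzero constant anisotropic mean
curvature stays within a bounded distance of its boundary and has
bounded curvature away from it. This holds for every smooth elliptic
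norm, and also for mean convex uniformly elliptic Weingarten disks.
For constant mean curvature these are the extrinsic estimates of Meeks
and Tinaglia. Our proof uses neither stable surfaces nor
Colding--Minicozzi theory, and it gives the curvature estimate for a
general class of fully nonlinear equations.
\end{abstract}
\maketitle

\section*{Introduction}

We show that embedded disks of nonzero constant anisotropic mean
curvature in $\R^3$ satisfy a priori curvature and radius estimates.
Let $F$ be a norm on $\R^3$, smooth away from the origin, which is
\emph{elliptic}: $D^2F(\nu)$ is positive definite on $\nu^\perp$ for
each unit vector $\nu$. If $\Sigma$ has unit normal $N$ and shape
operator $A=-dN$, its anisotropic mean curvature is
$$H_F=\tr\big(D^2F(N)\,A\big).$$
It is constant when $\Sigma$ is critical for $\int F(N)$ under a volume
constraint. The Euclidean norm gives constant mean curvature (CMC)
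surfaces. Our main theorem is as follows; distances in it are Euclidean.

\begin{theorem}\label{main}
Given a smooth elliptic norm $F$ and $\delta,h_0>0$, there are
$R=R(F)$ and $C=C(F,\delta,h_0)$ with the following property. If
$\Sigma\subset\R^3$ is a compact embedded disk with constant
$H_F=h\geq h_0$, then
\begin{enumerate}
\item $\dist(p,\partial\Sigma)\leq R/h$ for all $p\in\Sigma$;
\item $|A|(p)\leq C$ whenever $\dist(p,\partial\Sigma)\geq\delta$.
\end{enumerate}
\end{theorem}

No bound on area, total curvature or index is assumed, and $F$ need not
be close to the Euclidean norm or have a plane of symmetry. Rescaled
helicoids show that both conclusions fail for $h=0$.

The curvature estimate does not depend on a variational structure. Let
$\Phi(\nu,A)$ be a smooth function of a unit vector $\nu$ and a
symmetric endomorphism $A$ of $\nu^\perp$. A \emph{solution} is a smooth
oriented surface with $\Phi(N,A)=0$. We consider three conditions, in
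which $\Lambda\geq1$ is a constant.
\begin{itemize}
\item[(E)] \emph{Ellipticity.} For $P\geq0$ we have
$\Lambda^{-1}\tr P\leq\Phi(\nu,A+P)-\Phi(\nu,A)\leq\Lambda\tr P$.
Moreover $|D_\nu\Phi|\leq\Lambda(1+|A|)$, where $A$ is parallel
transported as $\nu$ varies.
\item[(R)] \emph{Reversal.} If $\Phi(\nu,A)=0$, then
$\Phi(-\nu,-A)\leq-\Lambda^{-1}$.
\item[(S)] \emph{Sphere.} Some closed surface $S$, with positive
principal curvatures for its inner normal, is a solution.
\end{itemize}
Condition (R) takes the place of $h\neq0$. Besides $H_F=h$, these
conditions hold for the Weingarten equations
\begin{equation}\label{wein}
k_1+k_2=\varphi\big((k_1-k_2)^2\big),\qquad \inf\varphi>0,\qquad
\sup_{\tau\geq0}4\tau\varphi'(\tau)^2<1,
\end{equation}
where $k_1,k_2$ are the principal curvatures and
$\varphi\in C^\infty[0,\infty)$.

\begin{theorem}\label{general}
Let $\Phi$ satisfy {\rm(E), (R), (S)}, and let $\Sigma$ be a compact
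embedded disk which is a solution.
\begin{enumerate}
\item If $\dist(p,\partial\Sigma)\geq\delta>0$, then
$|A|(p)\leq C(\Phi,\delta)$.
\item If the equation is \eqref{wein}, then
$\dist(p,\partial\Sigma)\leq R(\varphi)$ for all $p\in\Sigma$.
\end{enumerate}
\end{theorem}

Both theorems come from an estimate which is valid in every genus. We
say that $\Sigma$ \emph{bounds in} an open set $B$ if it is properly
embedded in $B$ and is the boundary in $B$ of an open set $\Omega$, with
$N$ pointing into $\Omega$ and $-N$ pointing out of it. A connected
properly embedded surface in a simply connected open set always bounds.

\begin{theorem}\label{area}
Let $\Phi$ satisfy {\rm(E)} and {\rm(R)}. There is $C=C(\Phi)$ such
that if $r\leq1$ and $\Sigma$ is a solution of total genus at most $g$
which bounds in $B_{20r}(x)$, then
$$\Area\big(\Sigma\cap B_r(x)\big)\leq C(r+gr^2),\qquad
\int_{\Sigma\cap B_r(x)}|A|^2\leq C\Big(\frac1r+g\Big).$$
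\end{theorem}

Colding and Minicozzi \cite{CM} proved that an embedded minimal disk
spirals like a helicoid near a point of large curvature, and that the
resulting multi-valued graph extends toward the boundary. Tinaglia
\cite{Ti} found the multi-valued graph in CMC disks and left its
extension open. Meeks and Tinaglia \cite{MT1,MT2} later extended such
graphs to a fixed scale and derived a contradiction from them. In this
way they proved Theorem \ref{main} for the Euclidean norm. Their
argument uses the uniqueness of the helicoid \cite{MR}, stable minimal
barriers, and the theory of \cite{CM}. These tools rest on curvature
estimates for stable surfaces without area bounds. Such estimates hold
for norms close to the Euclidean one \cite{Li}, but they are not
available for a general norm or for \eqref{wein}.

The closest earlier results for these equations are qualitative, and
extend Meeks' theorem \cite{Me} that there is no properly embedded CMC
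plane with nonzero mean curvature. See \cite{RS,AEG} for Weingarten
surfaces, and \cite{GMT} for integrands with three independent planes of
symmetry. Schoen and Simon \cite{SS} proved interior estimates for
embedded disks with quasiconformal Gauss map, assuming an area bound.
We note one limitation of our results. In the CMC case, \cite{MT2} also
proves the estimates with the intrinsic distance to the boundary. We do
not prove the intrinsic versions here.

Rather than follow a multi-valued graph outward, we bound the number of
sheets at the start. The argument has three parts.

First, suppose that the area in some ball is large. Passing to smaller
balls, we find one in which the area is still large and is comparable to
the area in the ball of four times the radius $r$. The Gauss--Bonnet
formula then makes a definite fraction of the surface graphical on the
scale $r$. By (R), each such graph has in front of it an empty layer of
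thickness comparable to $r^2$. Comparing volumes gives Theorem
\ref{area}.

Second, a blow-up at points of large curvature now has finite total
curvature and embedded ends. A loop around one of these ends bounds a
disk in which Hopf's line field has positive total index. This is
impossible, since all its singularities have negative index.

Third, a disk which goes far from its boundary can be cut along a loop
of bounded diameter, leaving a very large subdisk. We exclude this by
the Heintze--Karcher inequality in the anisotropic case, and by
Alexandrov reflection in the Weingarten case.

Section 1 collects the local properties of solutions. In Section 2 we
find flat pieces, and in Section 3 we use them to prove Theorem
\ref{area}. Section 4 contains the curvature estimate. In Section 5 we
find the loop of bounded diameter, and in Section 6 we prove the radius
estimates. The Appendix describes the ends of the blow-up limit.

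\section{Elliptic curvature equations}

This section fixes notation and records local facts, all of them
essentially known. We write $B_r(x)$ for Euclidean balls, $\BB_r(q)$ for
intrinsic balls and $K$ for the Gauss curvature. Constants $c,C>0$
depend only on $\Phi$ unless stated otherwise. Condition (E) is always
assumed.

We begin with the examples. For $\Phi=H_F-2$, condition (E) follows from
the ellipticity of $F$. Since $F$ is even, $\Phi(-\nu,-A)=-4$ when
$\Phi(\nu,A)=0$, which is (R). For (S), let $\xi=DF$ and take the Wulff
shape $S=\xi(S^2)$. At the point of $S$ with inner normal $N$ we have
$x=-\xi(N)$, so $D^2F(N)A=I$. For \eqref{wein}, take
$\Phi=k_1+k_2-\varphi$. The last condition in \eqref{wein} gives (E), the
second gives (R), and the round sphere of radius $2/\varphi(0)$ gives
(S). The equation $k_1+k_2=\mathcal H(N)$, with $\mathcal H$ smooth,
positive and even, is a further example; there (S) is proved in
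\cite{GG}.

We use the maximum principle in the following form. If a surface
$\Sigma'$ touches a solution $\Sigma$ at a point and lies locally on the
side toward which $N$ points, then $A_{\Sigma'}\geq A_\Sigma$ there.
Hence $\Phi(N,A_{\Sigma'})\geq0$.

By (E), a solution satisfies $a_1k_1+a_2k_2=-\Phi(N,0)$ at each point,
with $a_1,a_2\in[\Lambda^{-1},\Lambda]$. Squaring and dividing by
$a_1a_2$ gives
\begin{equation}\label{qc}
|A|^2\leq-C_1K+C_2 .
\end{equation}

\begin{definition}
A point $q\in\Sigma$ is \emph{$s$-flat} if $\BB_s(q)$ has compact
closure in the interior of $\Sigma$ and $|A|\leq1/s$ on $\BB_s(q)$.
\end{definition}

In this case $\BB_s(q)$ contains the graph of a function $u$ over the
closed disk of radius $s/4$ about $q$ in $T_q\Sigma$, with
$|\nabla u|\leq1$ and $|D^2u|\leq C/s$.

If we dilate a solution by a factor $\lambda\geq1$, it solves
$\lambda^{-1}\Phi(N,\lambda A)=0$. This equation satisfies (E) with the
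same $\Lambda$. Consider a graph $u$ in such a dilated solution, with
$\nabla u$ and $D^2u$ bounded. Differentiating the equation, we see that
$v=\partial_ku$ satisfies $a^{ij}v_{ij}+b^iv_i=0$, with $a^{ij}$
uniformly elliptic and $b^i$ bounded. Therefore
\begin{equation}\label{third}
|D^2v|^2\leq-C\det D^2v+C|\nabla v|^2 .
\end{equation}
Integrating \eqref{third} against a cutoff function bounds $u$ locally
in $W^{3,2}$. Nirenberg's estimate \cite[Theorem 12.4]{GT}, applied to
$v$, bounds $u$ locally in $C^{2,\alpha}$. These bounds do not depend on
$\lambda$.

The usual compactness statement follows. Suppose that a sequence of
dilated solutions passes through the origin, with $|A|$ uniformly
bounded on intrinsic balls about the origin whose radii tend to
infinity. Then a subsequence converges, in $C^2$ as local graphs, to a
complete connected immersed $C^{2,\alpha}$ surface $M$. Each compact
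subdomain of $M$ is the limit of diffeomorphic subdomains of the
surfaces in the sequence.

The next lemma is proved as in Choi and Schoen \cite{CS}.

\begin{lemma}\label{epsreg}
There is $\eps_0>0$ with the following property. If $s\leq1$, the ball
$\BB_s(q)$ has compact closure in the interior of a solution, and
$\int_{\BB_s(q)}|A|^2\leq\eps_0$, then every point of $\BB_{s/4}(q)$ is
$(s/4)$-flat.
\end{lemma}

\begin{proof}
Let $m$ be the maximum of $(s-\dist_\Sigma(q,\cdot))|A|$ on $\BB_s(q)$,
attained at $q'$. Suppose that $m>2$, and dilate by
$\lambda=|A|(q')>2$. Then $|A|(q')=1$ and $|A|\leq2$ on $\BB_1(q')$. The
$C^{2,\alpha}$ bound gives $|A|\geq1/2$ on a ball of definite radius.
This is impossible if $\eps_0$ is small. So $m\leq2$, and $|A|\leq4/s$
on $\BB_{s/2}(q)$.
\end{proof}

Assume now (S). Let $A_S(\nu)$ be the shape operator of $S$ at the point
with inner normal $\nu$. On a solution we set
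$$\sigma=A-A_S(N),$$
and regard $\sigma$ as a quadratic form. The following version of Hopf's
lemma is due to G\'alvez and Mira \cite{GM}. We include the short proof.

\begin{lemma}\label{hopf}
On a connected solution, either $\sigma\equiv0$ or the zeros of $\sigma$
are isolated. In the second case $\sigma$ is indefinite away from its
zeros, and the line field given by its positive eigenvalue has negative
index at each zero.
\end{lemma}

\begin{proof}
Since $\Phi(N,A)=\Phi(N,A_S(N))$, condition (E) shows that $\sigma$ is
indefinite wherever it is not zero. Near a zero of $\sigma$, write the
solution and the tangent translate of $S$ as graphs of $u$ and $\bar u$.
The function $w=u-\bar u$ solves a linear elliptic equation with smooth
coefficients. By \cite{HW}, either $w\equiv0$ near $0$, or the Taylor
series of $w$ starts with a homogeneous polynomial $P$ of degree
$k\geq3$ which is harmonic after a linear change of variables.

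In the first case $\sigma$ vanishes near the point. In the second,
define $y=y(x)$ by $\nabla\bar u(y)=\nabla u(x)$. Then
$y-x=O(|x|^{k-1})$, and
$$\sqrt{1+|\nabla u|^2}\,\sigma=D^2u(x)-D^2\bar u(y)
=D^2P(x)+O(|x|^{k-1}).$$
So the zero is isolated and has index $-(k-2)/2$. It also follows that
the interior of $\{\sigma=0\}$ is closed, which gives the alternative.
\end{proof}

\section{Finding flat pieces}

Here we show that if the area does not grow much from one ball to a
larger one, then a definite fraction of it consists of flat points.
Throughout the section $\Sigma$ is a solution of total genus at most
$g$, properly embedded in an open set which contains the closures of the
balls that appear. The first lemma is a variant of Ilmanen's local
Gauss--Bonnet estimate \cite{Il}.

\begin{lemma}\label{gb}
If $r\leq2$, then
$$\int_{\Sigma\cap B_r}|A|^2\leq
C\big(g+r^{-2}\Area(\Sigma\cap B_{2r})\big).$$
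\end{lemma}

\begin{proof}
Center the balls at the origin. For almost every $t\in(r,2r)$, the
surface $\Sigma$ meets $\partial B_t$ transversally in some number $b$
of closed curves. Let $\kappa$ be their curvature as space curves. By
Fenchel's theorem, $2\pi b\leq\int|\kappa|$. Since
$\chi(\Sigma\cap B_t)\geq-2g-b$, the Gauss--Bonnet formula gives
$$-\int_{\Sigma\cap B_t}K\leq4\pi g+2\int_{\Sigma\cap\partial B_t}|\kappa|.$$
The components of the curvature vector along the normals of $\Sigma$ and
of the sphere are at most $|A|$ and $1/t$. The sine of the angle between
these normals is $|\nabla_\Sigma|x||$. Hence
$|\kappa|\leq(|A|+1/t)/|\nabla_\Sigma|x||$.

Let $\phi(t)=\min\{1,2-t/r\}$ on $[0,2r]$. Multiply the inequality above
by $-(\phi^2)'(t)$ and integrate in $t$. By the coarea formula,
$$-\int_{\Sigma\cap B_{2r}}K\phi^2\leq4\pi g+
\frac4r\int_{\Sigma\cap B_{2r}}\phi\Big(|A|+\frac1r\Big),$$
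where $\phi=\phi(|x|)$. Now use \eqref{qc} and absorb the term
$\phi|A|/r$.
\end{proof}

We also need a standard bound for intrinsic neighborhoods. Let $T$ be
the union of $n$ intrinsic balls of radius $t$ with compact closures.
Then
\begin{equation}\label{tube}
\Area(T)\leq\pi t^2n+\frac{t^2}4\int_T|A|^2 .
\end{equation}
To see this, follow each geodesic issuing from a center for as long as
it minimizes the distance to the set of centers, up to length $t$. The
Jacobian $J$ of the exponential map satisfies $J(0)=0$, $J'(0)=1$ and
$J''=-KJ\leq\frac12|A|^2J$. Thus
$J(\tau)\leq\tau\big(1+\frac12\int|A|^2J\big)$, the integral being over
that segment. Integration in $\tau$ and in the angle gives \eqref{tube}.

\begin{lemma}\label{flat}
Given $C_*$, there are $\theta,c>0$ with the following property. Let
$r\leq1$ and $a=\Area(\Sigma\cap B_r)$, and suppose that
$$\int_{\Sigma\cap B_{2r}}|A|^2\leq C_*\,a\,r^{-2}.$$
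Then the $\theta r$-flat points of $\Sigma\cap B_{2r}$ have area at
least $ca$.
\end{lemma}

\begin{proof}
Let $s=4\theta r$, with $\theta\leq1/16$. Take a maximal family of
disjoint balls $\BB_s(q_1),\dots,\BB_s(q_n)$ with centers in
$\Sigma\cap B_r$. The balls $\BB_{2s}(q_i)$ cover $\Sigma\cap B_r$ and
lie in $B_{2r}$. By \eqref{tube},
$$a\leq4\pi s^2n+16\theta^2C_*a .$$
For small $\theta$ this gives $n\geq a/(8\pi s^2)$.

At most $C_*a/(\eps_0r^2)$ of the balls $\BB_s(q_i)$ have
$\int|A|^2>\eps_0$. This is at most $n/2$ if $\theta$ is small. For each
of the other balls, Lemma \ref{epsreg} shows that $\BB_{s/4}(q_i)$
consists of $\theta r$-flat points, and it has area at least $cs^2$.
\end{proof}

\section{The upper bound on area}

In this section we assume (R). We first show that flat pieces cannot
crowd together, and then prove Theorem \ref{area}. The following lemma
is a scale-dependent form of the one-sided regular neighborhood of
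\cite{MT3}. It needs a curvature bound only on the sheet through the
given point.

\begin{lemma}\label{gap}
There is $c_0>0$ with the following property. Let $s\leq1$, let $q$ be
an $s$-flat point of a solution $\Sigma$, and suppose that $\Sigma$
bounds $\Omega$ in $B_s(q)$. Then $\Omega$ contains the open ball of
radius $c_0s^2$ centered at $q+c_0s^2N(q)$.
\end{lemma}

\begin{proof}
Choose coordinates with $q=0$ and $N(q)=e_3$. Let $u$ be the graph
function on $\{|x|\leq s/4\}$, and put $\psi=1-16|x|^2/s^2$. Consider
the lens
$$L_t=\{|x|<s/4,\ \ u<x_3<u+t\psi\}.$$
Since $\Sigma$ is embedded, $L_t\subset\Omega$ for small $t>0$. We claim
that $L_{c_1s^2}\subset\Omega$ for a small constant $c_1$.

If not, let $t<c_1s^2$ be the largest value with $L_t\subset\Omega$.
Near the rim of the lens, $\Sigma$ consists only of the sheet through
$q$. So $\Sigma$ touches the graph of $u+t\psi$ from above at a point
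$z$ which is not on the rim. The normal of $\Sigma$ at $z$ points into
$L_t$, that is, downward. By the maximum principle, the graph of
$u+t\psi$ with its downward normal has $\Phi\geq0$ at $z$.

On the other hand, by (R), the graph of $u$ with its downward normal has
$\Phi\leq-\Lambda^{-1}$. Adding $t\psi$ changes the gradient by at most
$Ct/s$ and the Hessian by at most $Ct/s^2$. Since $|D^2u|\leq C/s$,
condition (E) shows that $\Phi$ changes by at most $Ct/s^2\leq Cc_1$.
This is a contradiction if $c_1$ is small, and the claim follows.

Finally $|u|\leq C|x|^2/s$, so $L_{c_1s^2}$ contains the required ball
if $c_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{area}]
Write $a(y,\rho)=\Area(\Sigma\cap B_\rho(y))$. Let $J$ be an absolute
constant such that every ball $B_{4\rho}(y)$ is covered by $J$ balls of
radius $\rho/2$ with centers in it. If $a(y,4\rho)>Ja(y,\rho)$, then
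there is $y'\in B_{4\rho}(y)$ with $a(y',\rho/2)>a(y,\rho)$.

Start from $(x,r)$, where we may assume $a(x,r)>0$, and repeat this step
as long as possible. All the balls $B_{4\rho}(y)$ which occur lie in
$B_{9r}(x)$. On this set the area of $\Sigma$ in balls of radius $\rho$
tends to zero uniformly with $\rho$. So the process stops, and it gives
$y$ and $\rho\leq r$ with
$$a:=a(y,\rho)\geq a(x,r),\qquad a(y,4\rho)\leq Ja .$$
If $a\leq g\rho^2$, the area bound follows. Otherwise Lemma \ref{gb}
gives
$$\int_{\Sigma\cap B_{2\rho}(y)}|A|^2\leq C_*\,a\,\rho^{-2},$$
with $C_*$ depending only on $\Phi$. By Lemma \ref{flat}, the set $E$ of
$s$-flat points in $B_{2\rho}(y)$, where $s=\theta\rho$, has area at
least $ca$.

Consider the map $(q,t)\mapsto q+tN(q)$ on $E\times(0,c_0s^2/2)$. By
Lemma \ref{gap}, $q$ is the unique point of $\Sigma$ nearest to
$q+tN(q)$, so the map is injective. Its Jacobian is
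$(1-tk_1)(1-tk_2)\geq1/4$, and its image lies in $B_{3\rho}(y)$.
Therefore
$$ca\cdot\frac{c_0\theta^2\rho^2}{8}\leq\Vol B_{3\rho}.$$
Thus $a\leq C\rho\leq Cr$, and the area bound is proved.

We have used only that $\Sigma$ bounds in $B_{9r}(x)$. So the same bound
holds for all balls of radius $r$ centered in $B_{2r}(x)$, and hence,
with a larger constant, for $B_{2r}(x)$. Lemma \ref{gb} now gives the
bound on $\int|A|^2$.
\end{proof}

\section{The upper bound on $|A|$}

We now assume (E), (R) and (S) and prove Theorem \ref{general}(1). The
proof is by contradiction. Theorem \ref{area} makes the blow-up limit a
surface of finite total curvature, and Lemma \ref{hopf} excludes such a
limit.

We may assume $\delta\leq1$. Suppose that $\Sigma_n$ are compact
embedded disks which are solutions, that $0\in\Sigma_n$, that
$\partial\Sigma_n$ misses $B_\delta(0)$, and that $|A|(0)\to\infty$. Let
$\Sigma_n'$ be the component of $\Sigma_n\cap B_\delta(0)$ containing
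$0$. It has genus zero and bounds in $B_\delta(0)$. With $r=\delta/20$,
Theorem \ref{area} gives
$$\int_{\Sigma_n'\cap B_r(0)}|A|^2\leq C/\delta .$$

Let $q_n$ maximize $(r-|x|)|A|$ on $\Sigma_n'\cap B_r(0)$, and put
$\lambda_n=|A|(q_n)$. Then $\lambda_n(r-|q_n|)\to\infty$, and
$|A|\leq2\lambda_n$ on the part of $\Sigma_n'$ within distance
$(r-|q_n|)/2$ of $q_n$. By Section 1, a subsequence of
$\lambda_n(\Sigma_n'-q_n)$ converges to a complete surface $M$. Using
\eqref{qc}, we have
\begin{equation}\label{limit}
|A|(0)=1,\qquad \int_M|A|^2<\infty,\qquad |A|^2\leq-C_1K .
\end{equation}
The following description of $M$ is proved in the Appendix.

\begin{lemma}\label{ends}
There is a compact connected domain $M_0\subset M$ with nonempty $C^1$
boundary such that each boundary curve $c$ has the following form. In
suitable coordinates, $M$ is near $c$ the graph of a function $u$ with
upward normal, and $c$ is the graph over a Jordan curve $\gamma$.
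Moreover:
\begin{enumerate}
\item near $c$, the domain $M_0$ projects to the inner side of $\gamma$;
\item $\det D^2u<0$ along $\gamma$;
\item if $\gamma$ is oriented counterclockwise, the regular closed curve
$\nabla u\circ\gamma$ has rotation number $m\geq1$.
\end{enumerate}
\end{lemma}

For large $n$, the dilated disk $\lambda_n(\Sigma_n-q_n)$ contains a
copy of $M_0$ whose boundary curves are graphs over the curves $\gamma$.
One of these boundary curves, $c_n$, bounds a disk $\Delta_n$ in the
dilated surface which contains the whole copy. After passing to a
subsequence, $c_n$ converges to a fixed boundary curve $c$ of $M_0$. Let
$u,\gamma,m$ be as in Lemma \ref{ends} for this curve. By (1), the
counterclockwise orientation of $\gamma$ is the boundary orientation of
$\Delta_n$.

The form $\sigma$ does not vanish identically on $\Sigma_n$, because
$|A|(q_n)\to\infty$. After dilation it becomes
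$A-\lambda_n^{-1}A_S(N)$, and along $c_n$ this converges to a positive
multiple of $D^2u$. By (2), the line field of Lemma \ref{hopf} along
$c_n$ is therefore homotopic to the field of positive eigenlines of
$D^2u$ along $\gamma$. Here we use that the lines on which an indefinite
form is positive make up an interval.

Let $\beta$ be the angle of this eigenline with the first axis. Keeping
its eigenlines fixed, we deform $D^2u$ through invertible matrices to
the reflection in the line of angle $\beta$. This deforms the vector
$(\nabla u\circ\gamma)'=D^2u\,\gamma'$ to a vector of angle
$2\beta-\arg\gamma'$. Along $\gamma$, the angle $\arg\gamma'$ increases
by $2\pi$. So (3) shows that $\beta$ increases by $\pi(m+1)$. By the
Poincar\'e--Hopf formula, the sum of the indices of the line field in
$\Delta_n$ is
$$1+\frac{\pi(m+1)-2\pi}{2\pi}=\frac{m+1}2>0 .$$
This contradicts Lemma \ref{hopf}, and Theorem \ref{general}(1) is
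proved.\qed

\section{Cutting a large disk along a small loop}

We continue to assume (E), (R) and (S). Our aim is the following
proposition, which reduces the radius estimate to the case of disks with
boundary in a ball of fixed size.

\begin{proposition}\label{neck}
There are $R_0,\ell_0,c>0$ with the following property. Let $\Sigma$ be
a compact embedded disk which is a solution, and suppose that
$R=\dist(p,\partial\Sigma)\geq R_0$ for some $p\in\Sigma$. Then there
are a smooth compact disk $\Delta\subset\Sigma$ and a point $a$ such
that $\partial\Delta\subset B_{\ell_0}(a)$ and
$\Delta\not\subset B_{cR^{1/3}}(a)$.
\end{proposition}

Let $\widetilde\Sigma$ be the component of $\Sigma\cap B_R(p)$
containing $p$, and let $\Omega$ be the domain that it bounds in
$B_R(p)$. The constants below do not depend on $R$, and $R$ is taken
large compared with them. By Theorems \ref{general}(1) and \ref{area},
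\begin{equation}\label{bdd}
|A|\leq C\ \text{ on }\widetilde\Sigma\cap B_{R-1}(p),\qquad
\Area\big(\widetilde\Sigma\cap B_\ell(x)\big)\leq C\ell^3,
\end{equation}
whenever $\ell\geq1$ and $B_{\ell+20}(x)\subset B_R(p)$. In particular,
intrinsic balls of radius $1/2$ centered in $B_{R-2}(p)$ have area at
least $c$.

The next two lemmas say that on a large scale $\Omega$ has the same
geometry as its boundary. The first is Meeks' sliding argument
\cite{Me}. The second is related to the maximum principle at infinity of
Ros and Rosenberg \cite{RR}.

\begin{lemma}\label{inradius}
There is $d_0$ such that every point of $\Omega\cap B_{R/2}(p)$ is
within distance $d_0$ of $\widetilde\Sigma$.
\end{lemma}

\begin{proof}
Translate $S$ so that it encloses the origin, and choose $d_0$ with
$2S\subset B_{d_0}(0)$. By (E), the dilate $2S$ has $\Phi<0$. If
$B_{d_0}(x)\subset\Omega$, slide $x+2S$ along the segment from $x$ to
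$p$. It first touches $\widetilde\Sigma$ from inside $\Omega$, which
contradicts the maximum principle.
\end{proof}

\begin{lemma}\label{chord}
Given $D$, there is $L\geq1$ with the following property. If
$y,z\in\widetilde\Sigma\cap B_{3R/4}(p)$ lie in the same component of
$\overline\Omega\cap B_D(y)$, then $\dist_\Sigma(y,z)\leq L$.
\end{lemma}

\begin{proof}
Let $\eps>0$ be small, depending on $D$ and $\Phi$, and put
$\ell=\sqrt{D/\eps}+D+1$. Let $\Sigma_1$ and $\Sigma_2$ be the
components of $\widetilde\Sigma\cap B_\ell(y)$ containing $y$ and $z$.
By \eqref{bdd}, an intrinsically $1$-separated subset of $\Sigma_1$ has
at most $C\ell^3$ points. So the lemma follows once we show that
$\Sigma_1=\Sigma_2$.

Suppose that they are different. Each separates $B_\ell(y)$, and they
are joined by a path whose interior lies in $\Omega\cap B_D(y)$. Hence
each lies on the side of the other toward which the normal points.
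Minimize
$$|y_1-y_2|+\eps|y_1-y|^2,\qquad y_1\in\Sigma_1,\ y_2\in\Sigma_2 .$$
The infimum is at most $D$, so by the choice of $\ell$ it is attained,
and $|y_1-y|\leq\sqrt{D/\eps}$ at the minimum. Let $v$ be the unit
vector in the direction $y_2-y_1$.

The open segment from $y_1$ to $y_2$ misses $\Sigma_2$. It also misses
$\Sigma_1$, because replacing $y_1$ by $y_1+tv$ would change the
function by at most $t(-1+2\sqrt{D\eps}+D\eps)<0$. So the segment lies
on the normal side of both surfaces. The first derivative conditions
then give
$$N(y_2)=-v,\qquad N(y_1)=v+O(\sqrt\eps).$$

Near $y_1$ and $y_2$, write the surfaces as graphs of $u_1$ and $u_2$
over $v^\perp$, with $v$ pointing upward. Their Hessians are bounded, by
\eqref{bdd}. Restrict the function that we minimized to pairs of points
on the same vertical line. Its second derivative condition gives
$$D^2u_2\geq D^2u_1-C\sqrt\eps\,I,$$
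where $C$ may depend on $D$. The graph of $u_1$ with its upward normal
is a solution. By (E), the graph of $u_2$ with its upward normal
therefore has $\Phi\geq-C\sqrt\eps$ at $y_2$. But it is a solution for
its downward normal, so (R) gives $\Phi\leq-\Lambda^{-1}$. This is a
contradiction for small $\eps$.
\end{proof}

The proof of the proposition uses a triangle argument like the one with
which Gromov and Lawson \cite{GL} pass from filling radius to width.

\begin{proof}[Proof of Proposition \ref{neck}]
Take $L$ from Lemma \ref{chord} with $D=2d_0+2$. Let $t=R/4$ and
$\rho=\dist_\Sigma(p,\cdot)$. Let $U$ be the component of $\{\rho>t\}$
which contains $\partial\Sigma$, and let $Z$ be its frontier in
$\Sigma$. Since $\Sigma$ is a disk and $\{\rho\leq t\}$ is connected,
$Z$ is a connected subset of $\{\rho=t\}$. We claim that its intrinsic
diameter is at most $100L$.

Suppose that $a,b\in Z$ and $m=\dist_\Sigma(a,b)>100L$. Form a loop
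$\tau$ from a minimizing geodesic from $p$ to $a$, a path from $a$ to
$b$ within distance $1$ of $Z$, and a minimizing geodesic from $b$ to
$p$. The map
$$f=(f_1,f_2)=\big(\rho,\dist_\Sigma(a,\cdot)\big):\Sigma\to\R^2$$
is $2$-Lipschitz. It sends the three arcs of $\tau$ into the half-planes
$$\{f_1+f_2\leq t\},\qquad\{f_1\geq t-1\},\qquad\{f_2-f_1\geq m-t\}.$$
The complement of their union is a triangle. It contains the point
$\zeta=(t-m/5,\,m/2)$, at distance at least $m/6>16L$ from each
half-plane. Thus $f\circ\tau$ has winding number $\pm1$ about $\zeta$.

We now extend $f$ to the domain, up to a bounded error. Cover
$\overline\Omega\cap B_{R/2}(p)$ by connected relatively open sets $V_j$
of diameter at most $1$. By Lemmas \ref{inradius} and \ref{chord}, the
points of $\widetilde\Sigma$ which are nearest to some point of $V_j$
form a set of intrinsic diameter at most $L$. Choose one of them, $q_j$.
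With a subordinate smooth partition of unity $\chi_j$, put
$\hat f=\sum\chi_jf(q_j)$. Then
\begin{equation}\label{ext}
|\hat f(x)-f(q)|\leq2L\quad\text{whenever $q\in\widetilde\Sigma$ is
nearest to $x$}.
\end{equation}
Using a cutoff function, choose also a continuous map
$\tilde f:\Sigma\to\R^2$ which equals $\hat f$ on $\BB_t(p)$ and
satisfies $|\tilde f-f|\leq2L$.

Let $\zeta'$, with $|\zeta'-\zeta|<1$, be a regular value of $\hat f$
and of its restriction to $\widetilde\Sigma$. Suppose that
$\hat f(x)=\zeta'$ and that $q$ is nearest to $x$. By \eqref{ext},
$|f(q)-\zeta|\leq3L$. Hence
\begin{equation}\label{far}
\rho(q)<t,\qquad\dist_\Sigma(q,\tau)>L .
\end{equation}
In particular $x\in B_{t+d_0}(p)$. So $\hat f^{-1}(\zeta')$ is a compact
one-manifold. Its boundary is $\tilde f^{-1}(\zeta')$, since this set
too lies in $\BB_t(p)$.

For $q\in\Sigma\setminus\tau$, let $w(q)$ be the winding number of
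$\tau$ about $q$ in the disk $\Sigma$. The loop $\tilde f\circ\tau$ has
winding number $\pm1$ about $\zeta'$, and therefore
\begin{equation}\label{degree}
\sum_{q\in\tilde f^{-1}(\zeta')}\operatorname{sign}
\big(\det d\tilde f(q)\big)\,w(q)=\pm1 .
\end{equation}
Now follow an arc of $\hat f^{-1}(\zeta')$. Nearby points of the arc
have nearest points within intrinsic distance $L$ of each other. By
\eqref{far}, all these nearest points lie in one component of
$\Sigma\setminus\tau$. So the two endpoints of the arc have the same
value of $w$. They have opposite signs, as $\overline\Omega$ is
oriented. The sum in \eqref{degree} is then zero, and this contradiction
proves the claim.

The compact set $\Sigma\setminus U$ is connected, and so is its
complement. Hence it is enclosed by a smooth Jordan curve in $U$ lying
within distance $1$ of $Z$. Let $\Delta$ be the disk bounded by this
curve, and fix $a\in Z$. Then $\partial\Delta\subset B_{100L+2}(a)$.
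Also $\Delta$ contains $\BB_t(p)$, which lies in $\widetilde\Sigma$ and
has area at least $ct$. By \eqref{bdd}, it does not fit in a ball of
radius $cR^{1/3}$ about $a$, if $c$ is small.
\end{proof}

\section{The radius estimates}

By Proposition \ref{neck}, the radius estimates for $H_F=2$ and for
\eqref{wein} follow from the next statement. This is the only place
where the special form of these equations is used.

\begin{proposition}\label{height}
Suppose that the equation is $H_F=2$ or \eqref{wein}. Given $\ell$,
there is $\ell'$ such that every compact embedded disk $\Delta$ which is
a solution and has $\partial\Delta\subset B_\ell(0)$ is contained in
$B_{\ell'}(0)$.
\end{proposition}

\begin{proof}[Proof for \eqref{wein}]
The solutions form a family which is invariant under isometries,
satisfies the interior and boundary maximum principles, and contains a
round sphere. Aledo, Espinar and G\'alvez \cite[Theorem 4]{AEG} proved
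that in such a family every compact graph with boundary in the base
plane has height at most a constant $h_1$, which depends only on the
radius of the sphere.

Let $e$ be a unit vector, and choose $s\in(\ell,\ell+1)$ so that
$\Delta$ is transverse to $\{x\cdot e=s\}$. Each component of
$\Delta\cap\{x\cdot e\geq s\}$ is a compact embedded solution with
boundary in that plane. By Alexandrov reflection, the part of it above
half its height is a graph. So $x\cdot e\leq\ell+1+2h_1$ on $\Delta$.
\end{proof}

\begin{proof}[Proof for $H_F=2$]
We use the anisotropic form \cite{HLMG} of the argument of Montiel and
Ros \cite{MoR}, keeping track of the boundary terms. Constants may
depend on $\ell$.

Let $\Delta'$ be a component of $\Delta\setminus\overline{B_\ell}$. It
separates $\R^3\setminus\overline{B_\ell}$. Call the bounded side $U'$.
At a point of $\Delta'$ farthest from the origin, the condition $H_F>0$
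forces $N$ to point into $U'$. So $\Delta'$ bounds $U'$. By Theorem
\ref{area} and the coarea formula, there is $s\in(\ell+1,\ell+2)$ such
that $\Delta'$ meets $\partial B_s$ transversally in curves of total
length at most $C$. Put $\Delta''=\Delta'\setminus B_s$ and
$U=U'\setminus B_s$.

Recall that $\xi=DF$, so that $\langle\xi(N),N\rangle=F(N)$ and
$d(\xi(N))=-D^2F(N)A$. The vector field
$$X=F(N)\,x-\langle x,N\rangle\,\xi(N)$$
is tangent to the surface. Differentiating, and using the symmetry of
$A$, we find
$$\operatorname{div}X=2F(N)+H_F\langle x,N\rangle .$$
Integrate this over $\Delta''$, and apply the divergence theorem to the
field $x$ on $U$. The terms on $\partial B_s$ are bounded, so
\begin{equation}\label{mink}
\Big|\int_{\Delta''}F(N)-3\Vol(U)\Big|\leq C .
\end{equation}

The eigenvalues of $D^2F(N)A$ are real with sum $2$. Write them as
$1+\mu$ and $1-\mu$, with $\mu\geq0$. Let $W$ be the convex body bounded
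by the Wulff shape $S$, and choose $d_0$ with $2W\subset B_{d_0}(0)$.
Take $y\in U$ with $|y|>s+d_0$. The body $y+2W$ is not contained in $U$,
for otherwise we could slide it radially outward and contradict the
maximum principle. Hence, as $t$ increases, $y+tW$ first touches
$\Delta''$ at some point $q$ and some $t<2$. At this contact
$$y=q+t\,\xi(N(q)),\qquad t\leq\frac1{1+\mu(q)} .$$
The Jacobian of $(q,t)\mapsto q+t\,\xi(N(q))$ is
$F(N)\big((1-t)^2-\mu^2t^2\big)$. Therefore
\begin{align*}
3\Vol(U)&\leq C+3\int_{\Delta''}F(N)\int_0^{1/(1+\mu)}
\big((1-t)^2-\mu^2t^2\big)\,dt\\
&=C+\int_{\Delta''}F(N)\Big(1-\frac{\mu^2}{(1+\mu)^2}\Big).
\end{align*}
Together with \eqref{mink}, this gives
\begin{equation}\label{defect}
\int_{\Delta''}\frac{\mu^2}{(1+\mu)^2}\leq C .
\end{equation}

Suppose now that the proposition fails. Then there are disks $\Delta_n$
with components $\Delta_n'$ which go from $\partial B_\ell$ to distances
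tending to infinity. Divide the region that they cross into more and
more spherical shells of increasing width. By \eqref{defect}, we find
$q_n\in\Delta_n'$ and $r_n\to\infty$ with $|q_n|>r_n+\ell+2$, such that
the integral of $\mu^2/(1+\mu)^2$ over $\BB_{r_n}(q_n)$ tends to zero.

By Theorem \ref{general}(1), the curvature is uniformly bounded on these
balls. So a subsequence of $\Delta_n-q_n$ converges to a complete
surface $M$ with $\mu\equiv0$, that is, with $D^2F(N)A=I$. Then
$x+\xi(N)$ is constant on $M$, so $M$ covers a translate of $S$ and is a
sphere. For large $n$ the disk $\Delta_n$ contains a diffeomorphic copy
of $M$, which is absurd.
\end{proof}

Propositions \ref{neck} and \ref{height} prove Theorem \ref{general}(2),
and also Theorem \ref{main}(1) for $h=2$. The rest of Theorem \ref{main}
follows by rescaling. A disk with $H_F=h$, dilated by $h/2$, has
$H_F=2$. This gives (1). If $\dist(p,\partial\Sigma)\geq\delta$, then
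after dilation this distance is at least $\delta h_0/2$. Theorem
\ref{general}(1) then gives $|A|(p)\leq hC(F,\delta h_0)$. Since
$h\leq R/\delta$ by (1), we obtain (2).\qed

\section*{Appendix. The ends of the blow-up limit}

Here we prove Lemma \ref{ends}. The description of the ends is close to
White's \cite{Wh}. We give the argument because $M$ is only known to be
$C^{2,\alpha}$, and because we need a curve on which $K<0$.

By \eqref{limit}, $K\leq0$, so $M$ is not compact. Also the Gauss map is
nonconstant, quasiregular and orientation reversing. By Huber's theorem
\cite{Hu}, $M$ is conformally a closed surface with finitely many
punctures. Near a puncture, Stoilow's factorization writes $N$ as a
quasiconformal homeomorphism followed by an anti-meromorphic function.
The spherical area of the image, counted with multiplicity, is finite.
By Picard's theorem the singularity is not essential. Hence $N$ extends
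across the puncture, and near it $N$ is a branched covering of some
degree $m\geq1$.

Fix a puncture, and choose coordinates in which the limit normal is
$e_3$. Let $E$ be a closed punctured disk about it on which $N$ is close
to $e_3$. The vertical projection $\pi$ is a local diffeomorphism on $E$
which distorts lengths by a bounded factor. Choose $R_1$ with
$\pi(\partial E)\subset\{|x|<R_1\}$. By completeness, paths in
$\{|x|>R_1\}$ lift to $E$. So $\pi$ is a covering map over this exterior
domain. The covering is not empty, because around points of $E$ far from
$\partial E$ we can lift arbitrarily large disks.

By \eqref{tube} and \eqref{limit}, intrinsic balls in $M$ have quadratic
area growth. The universal cover of $\{|x|>R_1\}$ has cubic area growth.
So a component of the covering has finite degree $d$, and it is then a
neighborhood of the puncture. Its curve over $\{|x|=R_1+1\}$ is a limit
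of simple closed curves on the same vertical cylinder, since the
surfaces $\Sigma_n$ are embedded. A simple closed curve on a cylinder
winds at most once around the axis, so $d=1$. Thus the end is the graph
of a function $u$ over an exterior domain, and $\nabla u\to0$ at
infinity.

Next we show that the zeros of $A$ are isolated. Write $M$ locally as a
graph of a function $u$, and let $w=\nabla\partial_1u$. The
corresponding maps for the approximating surfaces converge to $w$
uniformly and weakly in $W^{1,2}_{\rm loc}$. Their Jacobians converge in
the sense of distributions. So \eqref{third} passes to the limit and
gives
$$|Dw|^2\leq-C\det Dw+C|w|^2 .$$
In complex notation, $\bar w$ satisfies
$|\bar\partial\bar w|\leq k|\partial\bar w|+C|w|$ with $k<1$. By the
Bers--Nirenberg representation \cite{BN}, $\bar w$ is locally a
nonvanishing function times a holomorphic function of a homeomorphism.
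So either $w$ has isolated zeros, or it vanishes on an open set. In the
second case $K=0$ on that set, and then $A=0$ there by \eqref{limit}.
This is impossible, since $N$ is a nonconstant quasiregular map. Hence
$A$ has only isolated zeros, and $K<0$ at all other points.

Return to the end given by the graph of $u$. For small $\eps>0$, the
circle of radius $\eps$ has as its preimage under $\nabla u$, near
infinity, a Jordan curve $\gamma$ which covers the circle $m$ times. For
all but countably many $\eps$, this curve avoids the zeros of $A$. Then
$\det D^2u<0$ on $\gamma$, and $\gamma$ is a regular $C^1$ curve. The
map $\nabla u$ reverses orientation and sends the exterior of $\gamma$
to the interior of the circle. So if $\gamma$ is traversed
counterclockwise, $\nabla u\circ\gamma$ goes $m$ times counterclockwise
around the circle, and its rotation number is $m$.

Removing from $M$ the graph over the exterior of $\gamma$, for each end,
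leaves the required domain $M_0$.\qed

\end{document}
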